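\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\def\CA{\mathcal{A}} \def\CC{\mathcal{C}} \def\CE{\mathcal{E}}
\def\CN{\mathcal{N}} \def\CO{\mathcal{O}} \def\CS{\mathcal{S}}
\def\CU{\mathcal{U}} \def\FE{\mathfrak{E}} \def\FG{\mathfrak{G}}
\def\fn{\mathfrak{n}} \def\fm{\mathfrak{m}}
\def\bG{\mathbf{G}} \def\bT{\mathbf{T}} \def\bU{\mathbf{U}}
\def\bP{\mathbf{P}} \def\Fp{\mathbb{F}_p}
\def\End{\mathrm{End}} \def\Hom{\mathrm{Hom}} \def\Ext{\mathrm{Ext}}
\def\Ind{\mathrm{Ind}} \def\Res{\mathrm{Res}} \def\Br{\mathrm{Br}}
\def\Ann{\mathrm{Ann}} \def\Proj{\mathrm{Proj}} \def\ad{\mathrm{ad}}
\def\op{\mathrm{op}} \def\ev{\mathrm{ev}} \def\ord{\mathrm{ord}}
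\def\ten{\otimes} \def\eps{\varepsilon}

\title{On stable equivalences of Morita type and the number of
simple modules of a block}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A conjecture of Auslander and Reiten predicts that stably equivalent
algebras have the same number of nonprojective simple modules. We prove
this for stable equivalences of Morita type between arbitrary blocks of
finite groups in odd characteristic. The proof compares the two blocks
at elementary abelian subgroups, whose automisers turn out to agree up
to normal subgroups generated by transvections. The final count uses
the recent proof of Alperin's weight conjecture.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $k$ be an algebraically closed field of prime characteristic $p$.
For a finite-dimensional algebra $A$, let $\ell(A)$ be the number of
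isomorphism classes of simple $A$-modules. Auslander and Reiten
conjectured that a stable equivalence preserves the number of
nonprojective simple modules \cite[Conjecture (5)]{ARS}, and
Mart\'inez-Villa \cite{MV} reduced this to selfinjective algebras. The
stable equivalences of block theory are those {\it of Morita type}
\cite{Broue}. They are given by two bimodules, projective on either
side, which are inverse to each other up to projective bimodules. For
these the conjecture is known for tame blocks \cite{ZZ}, and if one
algebra is the group algebra of a $p$-group \cite{Lin96}.

\begin{Theorem} \label{thm1}
Suppose that $p$ is odd. Let $G$, $H$ be finite groups and let
$B=kGb$, $B'=kHc$ be block algebras. If there is a stable equivalence
of Morita type between $B$ and $B'$, then $\ell(B)=\ell(B')$.
\end{Theorem}

\begin{Corollary} \label{cor1}
In the situation of Theorem \ref{thm1}, the two blocks have the same
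number of ordinary irreducible characters.
\end{Corollary}

Both statements rely on Alperin's weight conjecture \cite{Alp} in the
following form, which is the main theorem of the preprint \cite{AWC}.

\medskip\noindent
(AWC) {\it The number of simple modules of any block of any finite
group equals the number of conjugacy classes of its weights.}

\medskip
This expresses $\ell(B)$ in local terms. By work of Puig \cite{Puig},
the local structure is preserved by stable equivalences with
endopermutation source. No such result is available for arbitrary
sources, a difficulty pointed out for instance in \cite{KL}. We replace
it by the two theorems below, which do not use (AWC).

Call a $B$-subpair $(E,e)$ {\it tight} if $E\neq1$ and
$E=\Omega_1(Z(P))$ for a defect group $P$ of $kC_G(E)e$. Let $p$, $B$,
$B'$ be as in Theorem \ref{thm1}.

\begin{Theorem} \label{thm2}
A stable equivalence of Morita type induces a bijection
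$(E,e)\mapsto(E',e')$ between the conjugacy classes of tight subpairs
of $B$ and of $B'$. The groups $E$ and $E'$ have the same rank. The
blocks $kC_G(E)e$ and $kC_H(E')e'$ have the same defect and the same
number of simple modules.
\end{Theorem}

\begin{Theorem} \label{thm3}
Let $(E,e)$, $(E',e')$ be as in Theorem \ref{thm2}. The groups
$W=N_G(E,e)/C_G(E)$ and $W'=N_H(E',e')/C_H(E')$ have normal subgroups
$\Gamma$ and $\Gamma'$, generated by transvections of $E$ and $E'$,
such that $|\Gamma|=|\Gamma'|$ and $W/\Gamma\cong W'/\Gamma'$.
\end{Theorem}

Theorem \ref{thm1} is deduced in Section \ref{final} from more precise
forms of these results. We do not settle the case $p=2$.

\bigskip\noindent{\bf Notation.}
From now on $p$ is odd. We assume that the blocks have positive defect,
the other case being trivial, and we fix a $B'$-$B$-bimodule $M$
inducing a stable equivalence of Morita type. Modules are finitely
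generated left modules. The letter $K$ denotes an algebraically closed
extension of $k$; scalars are extended to $K$ without comment. For an
elementary abelian $p$-group $E$ we identify $E_K=E\ten_{\Fp}K$ with
$J(KE)/J(KE)^2$, and a {\it lift} of $\xi\in E_K$ is a preimage in
$J(KE)$. Subspaces defined over $\Fp$ are called {\it rational}. If $x$
is an operator with $x^p=0$, then {\it free over $x$} means free over
$K[x]/(x^p)$. We refer to \cite{LinBook} for blocks and to \cite{Ben}
for support and rank varieties.

\begin{Remark}
Lemma \ref{localise} is a variant of results of Benson \cite{Ben95} and
Carlson and Rickard \cite{CRi} on modules whose variety is a line.
Varieties were applied to stable equivalences by Carlson and Rouquier
\cite{CRo}. The alternating sums in Section \ref{final} follow the
method of Kn\"orr and Robinson \cite{KR}.
\end{Remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
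\section{On modules with a nilpotent endomorphism}

Set $\Lambda=K[t]/(t^p)$, a Hopf algebra with $t$ primitive. For a
symmetric $K$-algebra $A$, let $\CC(A)$ be the stable category of those
$\Lambda\ten A$-modules which are projective over $A$. It is
$2$-periodic: $\Hom^*(N,N')$ is the $\mathbb{Z}/2$-graded cohomology
of $\Hom_A(N,N')$ with respect to $\ad(t)$ and $\ad(t)^{p-1}$. As in
\cite{Eis}, $\CC(A)$ is the homotopy category of the dg category of
matrix factorisations of $t^p$ on projective $A[t]$-modules. Let
$\kappa$ be the factorisation $(t,t^{p-1})$ over $K[t]$, which
corresponds to the $\Lambda$-module $K$, and let $\FE$ be its dg
endomorphism algebra. As $p$ is odd, $H^*(\FE)=K[\eps]$ with $\eps$ odd
and $\eps^2=0$.

For $z\in A$ with $z^p=0$, let $A_z$ be $A$ with $t$ acting as right
multiplication by $z$. If $z$ is central, the {\it twist} $N(z)$ is
obtained from $N$ by replacing $t$ by $t+z$. In this case $A_z=A_0(z)$
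has derived endomorphism algebra $A^\op\ten\FE$. For
$\lambda\in K^\times$, the module $\sigma_\lambda N$ is obtained by
replacing $t$ by $\lambda t$. Since $N=A_0\ten_AN$, the algebra
$$\Ext^*_{\Lambda\ten A\ten A^\op}(A_0,A_0)=H^*(\Lambda,K)\ten HH^*(A)$$
acts on $\CC(A)$ by natural endomorphisms, the periodicity class acting
as $1$. Twisting is tensoring with the invertible bimodule $A_z$, and
conjugation by $A_z$ is an automorphism of this algebra. Hence twisting
preserves the set of natural endomorphisms so obtained.

An object $N$ of $\CC(KG)$ decomposes according to the maximal ideals
of $H^\ev(G,K)$. Those which occur form the {\it support} of $N$. By
Quillen's stratification, every maximal ideal has the form $[\xi]$ with
$\xi\in E_K$, for an elementary abelian $p$-subgroup $E$ of $G$. If $E$
is minimal, then $(E,\xi)$ is unique up to conjugacy. We apply the
Avrunin--Scott theorem to $\Lambda\ten KG\cong K(C_p\times G)$. With a
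suitable sign in the definition of $[\xi]$, it gives for any lift
$\alpha$ of $\xi$:
\begin{equation} \label{rank}
[\xi]\text{ is in the support of }N\iff
N\text{ is not free over }t-\alpha .
\end{equation}
For a block algebra $R$ over $K$, let $\CS(R)$ be the full subcategory
of $\CC(R)$ of objects supported at $[0]$. Let $\fn(R)$ be the space of
$z\in Z(R)$ with $z^p=0$, and $\fn_0(R)$ the set of $z\in\fn(R)$ over
which $R$ is not free.

\begin{Lemma} \label{generate}
The object $R_0$ generates $\CS(R)$ as a thick subcategory. The set
$\fn_0(R)$ is a subspace, and twisting by its elements preserves
$\CS(R)$.
\end{Lemma}

\begin{proof}
Let $R$ be a block algebra of $KC$ and $N\in\CS(R)$. Some homogeneous
system of parameters of $H^\ev(C,K)$ acts as zero on $N$. So $N$ is a
summand of its tensor product with the corresponding Koszul object,
which is a perfect complex of $KC$-modules. The module $N\ten KC$ is
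filtered by copies of $(KC)_0$, and the first assertion follows.

For $z\in\fn(R)$ the algebra $\End^0(R_z)=R^\op$ is indecomposable, so
the support of $R_z$ is a single point. By (\ref{rank}), we have
$z\in\fn_0(R)$ if and only if $R_z\in\CS(R)$. By the first assertion,
this holds if and only if twisting by $z$ maps $\CS(R)$ to itself. Thus
$\fn_0(R)$ is closed under addition, and clearly it is closed under
scalars.
\end{proof}

A {\it $B$-vector} is a pair $(\xi,e)$, where $(E,e)$ is a $B$-subpair
with $E\neq1$ elementary abelian, and $\xi\in E_K$ lies in no proper
rational subspace. We then write $C=C_G(E)$ and $R=KCe$, and $\alpha$
denotes a lift of $\xi$. Primes indicate the same notation for $B'$.
Let $\CC^\circ(B)$ consist of the objects of $\CC(B)$ which are free
over $t$.

\begin{Lemma} \label{localise}
The functors $N\mapsto\Ind_C^G N(\alpha)$ give an equivalence
$\bigoplus\CS(R)\to\CC^\circ(B)$, where the sum runs over the conjugacy
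classes of $B$-vectors.
\end{Lemma}

\begin{proof}
By (\ref{rank}), twisting by $\alpha$ identifies the objects of
$\CC(KC)$ supported at $[0]$ with those supported at $[\xi]$. Let $N_1$
be one of the latter. Then $\Ind N_1$ is supported at $[\xi]$. An
element of $G$ which fixes $\xi$ lies in $C$. Hence, by (\ref{rank})
and Mackey's formula, the $[\xi]$-component of $\Res\,\Ind N_1$ is
$N_1$. So induction is fully faithful on these objects. Its right
adjoint, the $[\xi]$-component of restriction, kills no nonzero object
supported at $[\xi]$, again by (\ref{rank}). Therefore induction is an
equivalence between the objects supported at $[\xi]$. Under this
equivalence $b$ acts as $\Br_E(b)$, whence the result.
\end{proof}

A projective bimodule sends modules free over $t$ to projective
modules. So $M\ten_B-$ is an equivalence
$\CC^\circ(B)\to\CC^\circ(B')$. The categories $\CS(R)$ are
indecomposable by Lemma \ref{generate}. We obtain a bijection between
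the classes of $B$-vectors and of $B'$-vectors, written
$(\xi,e)\sim(\xi',e')$, and equivalences
$$\Psi:\CS(R)\longrightarrow\CS(R').$$
The object $\Psi N$ is the $[0]$-component of
$(e'Me\ten_RN(\alpha))(-\alpha')$. In particular $\Psi$ preserves
derived endomorphism algebras and commutes with $\eps$. Taking $N=R_0$
shows that $(\xi,e)\sim(\xi',e')$ if and only if $e'Me$ is not free
over the operator $m\mapsto m\alpha-\alpha'm$.

\begin{Lemma} \label{specialise}
Let $(\xi,e)\sim(\xi',e')$, and let $Z$ be the closure over $k$ of the
point $(\xi,\xi')$. Both projections of $Z$ are finite morphisms. If
$(\xi_0,\xi_0')$ is a nonzero point of $Z$, then
$(\xi_0,e_0)\sim(\xi_0',e_0')$, where the blocks $e_0$, $e_0'$ are
determined by inclusion of subpairs in $(E,e)$, $(E',e')$.
\end{Lemma}

\begin{proof}
The variety $Z$ lies in the rank variety of the $kE'$-$kE$-bimodule
$e'Me$. This is a closed cone which meets both factors only in zero,
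since $M$ is projective on either side. So the projections are finite.
The idempotent $e(1-e_0)$ is killed by $\Br_E$. Hence $e'Me(1-e_0)$ is
projective relative to the subgroups $E'\times E_1$ with $E_1<E$, and
its rank variety does not contain $(\xi,\xi')$. The same applies to
$e'(1-e_0')$. Thus $(\xi,\xi')$, and with it $Z$, lies in the rank
variety of $e_0'e'Mee_0$, a summand of $e_0'Me_0$.
\end{proof}

Fix $(\xi,e)\sim(\xi',e')$. Let $\CN$ be the class of $N\in\CS(R)$ with
$\End^*(N)\cong R^\op\ten K[\eps]$ as graded $K[\eps]$-algebras. Let
$\CA$ be the algebra of natural endomorphisms of the objects of $\CN$
induced by $HH^\ev(R)$. It is finite-dimensional, because $HH^*(R)$ is
finite over $H^\ev(C,K)$ and a fixed power of the ideal $[0]$ acts as
zero on $\CN$. We use $\Psi$ to regard natural endomorphisms on
$\CS(R')$ as acting on $\CN$, and we write $t'$ for the one coming from
$t$.

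\begin{Lemma} \label{operators}
The image of $HH^\ev(R')$ is also $\CA$, and $t-t'\in\CA$. Twisting by
$\fn_0(R)$ preserves $\CA$.
\end{Lemma}

\begin{proof}
On $\CN$ the class $\eps$ kills all odd endomorphisms. So $\CA$ is the
image of the whole even part of $H^*(\Lambda,K)\ten HH^*(R)$, and it is
unaffected by twists, including those by $\alpha$ and $\alpha'$.

Next we compare $C$ with $G$, using the transfer maps in Hochschild
cohomology \cite{Lin99}. A class in $HH^\ev(KG)$ acts on
$\Ind N(\alpha)$ by the endomorphism induced from the action of its
transfer to $HH^\ev(KC)$. Conversely, let $\zeta\in HH^\ev(KC)$. Let
$\fm$ be the ideal $[\xi]$ of $H^\ev(G,K)$ and $n=\dim R$. Choose
$f\in H^\ev(C,K)$ without constant term which maps to the primitive
idempotent belonging to $[\xi]$ in $H^\ev(C,K)/\fm^nH^\ev(C,K)$. For
all $N\in\CN$, the class $f$ acts on $\Res\,\Ind N(\alpha)$ as the
projection onto $N(\alpha)$. So the transfer of $\zeta f$ to $KG$ acts
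on $\Ind N(\alpha)$ as $\Ind(\zeta)$.

Thus $\CA$ is the image of the even classes of positive degree in
$HH^*(B)$. In positive degrees $M$ induces isomorphisms
$HH^i(B)\cong HH^i(B')$ compatible with the actions. This proves the
first assertion. Finally $t'=t+\alpha-\alpha'$.
\end{proof}

\begin{Proposition} \label{linear}
Let $(\xi,e)\sim(\xi',e')$, and let $F=k(\xi,\xi')$ be the field
generated by the coordinates of $\xi$ and $\xi'$. Then $\xi=L\xi'$ and
$\xi'=L'\xi$ for matrices $L$, $L'$ with entries in $F^p$. In
particular $F$ is finite and separable over $k(\xi)$ and over
$k(\xi')$.
\end{Proposition}

\begin{proof}
Choose bases $u_i$ of $E$ and $v_j$ of $E'$, and use the lifts
$\alpha=\sum\xi_i(u_i-1)$ and $\alpha'=\sum\xi_j'(v_j-1)$. Set
$X=\Psi R_0$, so that $\End^0(X)=R^\op$. Then $v_j$ acts on $X$ as an
element $w_j\in Z(R)$ with $w_j^p=1$, and $t$ acts on $X$ as
$$x=\sum_i\xi_i(u_i-1)e-\sum_j\xi_j'(w_j-1).$$

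We show first that the coefficients of $w_j$ lie in $F^p$. The maximal
ideals of $H^\ev(C',K)$ over the ideal $[\xi']$ of $H^\ev(H,K)$ come
from conjugates of $\xi'$. Hence there is $f=\sum a_if_i$, with
$a_i\in k(\xi')$ and $f_i\in H^\ev(C',k)$ of positive degree, which is
$1$ at $[\xi']$ and $0$ at the others. For a large power $q$ of $p$,
the class $f^q$ acts on $Me$ as the projection onto the
$[\xi']$-component. The proof of Lemma \ref{operators}, applied to
$v_jf^q$, shows that $w_j$ is the action on $R_\alpha$ of
$\sum a_i^q\zeta_i$, with $\zeta_i\in HH^\ev(kCe)$. This action is
computed by restricting along $\Lambda\to KE\to R$, $t\mapsto\alpha$.
Now $HH^*(kE,kCe)$ is generated over $kCe$ by classes of degree one,
which restrict to $\xi_i\eps$, and classes of degree two, dual to the
relations $(u_i-1)^p$, which restrict to $\xi_i^p$. As $\eps^2=0$, the
claim follows.

We show next that $x\in\fn_0(R)$. Left and right composition with $t$
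give commuting operators $t_1$, $t_2$ on $D=\End_{R'}(X)$. Since $X$
generates $\CS(R')$, we have $\Hom^*(\sigma_\lambda X,X)\neq0$ for all
$\lambda\neq0$. So $D$ is not free over $t_1-\lambda t_2$, and its rank
variety is the whole plane. The cohomology of $D$ with respect to
$t_1-t_2$ is $R$ in each positive degree, with $t_1$ acting as $x$. If
this were free over $x$, the Lyndon--Hochschild--Serre spectral
sequence would show that the cohomology groups of $D$ over
$K[t_1,t_2]/(t_1^p,t_2^p)$ have bounded dimension. That is impossible
for a variety of dimension two.

The subspace $\fn_0(R)$ is defined over $k$, and it meets the span of
the $(u_i-1)e$ trivially, since $R$ is free over $KE$. Choose a linear
map $\fn(R)\to E_K$, defined over $k$, which kills $\fn_0(R)$ and sends
$(u_i-1)e$ to $u_i$. Applying it to $x$ gives $\xi=L\xi'$. Hence
$F=F^p(\xi')$ and $\Omega_{F/k(\xi')}=0$, so $F/k(\xi')$ is finite and
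separable. The rest follows by symmetry.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm2}}

We keep $(\xi,e)\sim(\xi',e')$, with arbitrary lifts $\alpha$,
$\alpha'$. Our first aim is to cancel the factor $\Lambda$ from $\Psi$.

\begin{Proposition} \label{untwist}
There is a unique $z\in\fn_0(R)$ such that $t$ is zero in
$\End^0(\Psi R_z)$.
\end{Proposition}

\begin{proof}
Set $\CU=\CA+Kt=\CA+Kt'$. The autoequivalences $\sigma_\lambda$,
$\sigma_\lambda'=\Psi^{-1}\sigma_\lambda\Psi$ and the twists by
$\fn_0(R)$ preserve $\CN$. By Lemma \ref{operators} they act on $\CU$
and preserve $\CA$. For $\sigma$, the element $t$ has weight $1$. The
image of $HH^{2j}(R)$ has weight $pj$, because the periodicity class is
dual to the relation $t^p$. The analogous statements hold for $\sigma'$
and $t'$. If $t\in\CA$, then $t=t'=0$ by weights, so $\fn_0(R)=0$ and
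we are done. We may thus assume $\CU=Kt\oplus\CA$. The weight zero
space of $\sigma$ is $Z(R)$, and the annihilator $I_0$ of $R_0$ in
$\CU$ is the sum of the positive weight spaces. For $I_z=\Ann(R_z)$ we
have
\begin{equation} \label{ann}
I_z\cap(Kt\oplus Z(R))=K(t-z).
\end{equation}

Let $\bU$ be the group of twists, acting on $\CU$. The commutator of
$\sigma_\lambda$ with the twist by $z$ is the twist by $(\lambda-1)z$.
So $\bU$ is a closed connected subgroup of $GL(\CU)$, and so is the
group $\bG$ generated by $\bU$, $\sigma$ and $\sigma'$. Consider the
orbits $O=\bG I_0$ and $\bU I_0=\{I_z\}$ in the Grassmannian of $\CU$.

\smallskip\noindent{\it Step 1: $\bU I_0$ is open in $O$.}
The group $\bG$ is the set of values of a single word $w_\mu$ in the
three families of generators, where $\mu$ runs over a product $\Omega$
of copies of $K^\times$ and $\fn_0(R)$. Choose a $K[[s]]$-point of
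$\Omega$ which is generic over $K$ and reduces to the identity
parameter. Apply the corresponding functors successively to $R_0[[s]]$.
Each application of $\Psi^{\pm1}$ consists of tensoring with a bimodule
and taking the $[0]$-component. The latter is possible over $K[[s]]$,
because there are no extensions between modules with disjoint supports,
so that the decomposition of the special fibre lifts. The lift induces
the required decomposition of the generic fibre, since all supports lie
in a fixed finite set defined over $K$ and freeness is an open
condition.

We obtain a deformation of the direct sum of $R_0$ and a projective
module. The projective summand lifts and splits off. So the geometric
generic fibre is stably isomorphic to $R_y$ for some $y$ with $y^p=0$.
Its stable endomorphism algebra has dimension $\dim R$ and is a
quotient of the centraliser of $y$. Hence $y$ is central, and then it
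lies in $\fn_0$. By specialisation, $w_\mu R_0$ has the form $R_z$ for
$\mu$ in a dense subset of $\Omega$. Thus the orbit $\bU I_0$ is dense,
hence open, in $O$.

\smallskip\noindent{\it Step 2: if $\bT$ is a maximal torus of $\bG$
containing $\sigma$, then $N_\bG(\bT)$ fixes $I_0$.}
The centraliser of $\bT$ preserves the weight spaces of $\sigma$, so it
fixes $I_0$. The $\bT$-weight of $t$ is the character $\chi$ of $\bG$
on $\CU/\CA$. It suffices to consider the reflection in a root $a$ of
$\bG/R_u(\bG)$. It is represented in the centraliser of
$\bT_a=(\ker a)^\circ$, which is connected. If it moves $I_0$, then by
Step 1 some $I_z$ with $z\neq0$ is fixed by $\bT_a$. By (\ref{ann}),
the torus $\bT_a$ acts on $z$ through $\chi$. So $Z(R)$ has a
$\bT$-weight $\chi-ma$ with $m\in\mathbb{Q}$. Its restriction to
$\sigma$ is $0$, and that of $\chi$ is $1$. The reflected weight
$\chi+ma$ occurs in $\CU$ and restricts to $2$. This is impossible,
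since $2$ is neither $1$ nor a multiple of $p$.

\smallskip\noindent{\it Step 3: $O=\bU I_0$.}
Let $\bP$ consist of the $g\in\bG$ for which
$\sigma_\lambda g\sigma_\lambda^{-1}$ has a limit as $\lambda\to0$.
This group fixes $I_0$ and maps onto a parabolic subgroup of
$\bG/R_u(\bG)$. By Step 2 the stabiliser of $I_0$ maps onto
$\bG/R_u(\bG)$, so $O=R_u(\bG)I_0$. Each element of $R_u(\bG)$ is a
product $gh$ with $h\in\bP$ and
$\sigma_\lambda g\sigma_\lambda^{-1}\to1$ as $\lambda\to\infty$; see
\cite[\S2.1]{CGP}. Hence every $\sigma$-orbit in $O$ has $I_0$ in its
closure. As $\bU I_0$ is open and $\sigma$-stable, it equals $O$.

\smallskip
Choose $g\in\bG$ with $g\sigma'g^{-1}\subseteq\bT$. The line $Kgt'$ is
a weight space of $g\sigma'g^{-1}$, hence is $\bT$-stable. It is not
contained in $\CA$, so it has weight $\chi$ and equals $Kt$. By Step 3
and (\ref{ann}), exactly one member of $O$ contains $t$. Therefore
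exactly one $I_z$ contains $t'$.
\end{proof}

By a {\it periodic complex} we mean a $\mathbb{Z}/2$-graded complex
$Y=Y^0\oplus Y^1$ of projective modules. It has a class
$[Y]=[Y^0]-[Y^1]$ in $K_0$.

\begin{Proposition} \label{complex}
Let $X=\Psi R_z$ be as in Proposition \ref{untwist}. Then
$X\cong Y\ten\kappa$ for a periodic complex $Y$ over $R'$, unique up to
homotopy equivalence. In the homotopy category, $\End^0(Y)\cong R^\op$
and $\End^1(Y)=0$, and $R'$ lies in the thick subcategory generated by
$Y$. Moreover $Y$ comes from a bounded complex of projective
$kC'e'$-modules by reducing degrees modulo $2$.
\end{Proposition}

\begin{proof}
For any matrix factorisation $X$, the cone of $t$ on $X$ is isomorphic
to $(X/tX)\ten\kappa$. Indeed, both functors have as kernel the
factorisation of $s^p-t^p$ attached to the residue field of
$K[s,t]/(s^p-t^p)$. So our $X$ is a summand of $(X/tX)\ten\kappa$. For
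periodic complexes we have
$$\Hom^*(Y_1\ten\kappa,Y_2\ten\kappa)=\Hom^*(Y_1,Y_2)\ten K[\eps].$$
As $\eps$ is nilpotent, the functor $-\ten\kappa$ preserves
indecomposability and reflects isomorphism. This gives existence and
uniqueness of $Y$. Reduction modulo $\eps$ gives $\End^*(Y)$. Since $X$
generates $R'\ten\kappa$, reduction modulo $t$ shows that $Y$ generates
$R'$.

The vanishing of $\End^1(Y)$ implies that the differential $d$ has an
open orbit in the variety of differentials on $Y^0\oplus Y^1$. This
variety is defined over $k$, so the orbit has a $k$-point. The orbit is
also stable under $d\mapsto\lambda d$. A cocharacter of the stabiliser
of $d$ then gives a $\mathbb{Z}$-grading of $Y^0$ and $Y^1$ for which
$d$ has some degree $m>0$. After decomposing $Y$ according to degrees
modulo $2m$, we can regrade so that $d$ has degree $1$ and parities are
unchanged.
\end{proof}

\begin{Lemma} \label{independent}
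Let $\Pi$ be a $p'$-subgroup of $N_H(E',e')$ which fixes the homotopy
type of $Y$. The classes of the pairwise nonisomorphic indecomposable
summands of $\Ind Y$ in the homotopy category are linearly independent
in $K_0(R'\rtimes\Pi)/p$.
\end{Lemma}

\begin{proof}
Let $\CE$ be the dg endomorphism algebra over $R'$ of
$\bigoplus_{g\in\Pi}{}^gY$. The group $\Pi$ acts on $\CE$ and on
$A=H^*(\CE)$, which is a matrix algebra over $R^\op$. The algebra
$\CE\rtimes\Pi$ is the dg endomorphism algebra of a sum of copies of
$\Ind Y$. Since $Y\ten\kappa\cong\Psi R_z$, the dg algebras
$\CE\ten\FE$ and $A\ten\FE$ are quasi-isomorphic, by a chain of maps
inducing the identity on $A\ten K[\eps]$.

We may take this quasi-isomorphism to be equivariant. To see this, form
minimal $A_\infty$-models \cite{Keller} of both algebras using
$\Pi$-equivariant contractions. The $A_\infty$-isomorphisms between
them with identity linear part form a torsor under the group of
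$A_\infty$-automorphisms with identity linear part. This group is
complete for its filtration by arity, and the successive quotients are
elementary abelian $p$-groups. As $\Pi$ is a $p'$-group, successive
approximation gives a $\Pi$-fixed element of the torsor.

So $(\CE\rtimes\Pi)\ten\FE$ is quasi-isomorphic to
$(A\rtimes\Pi)\ten\FE$. Hence for each simple right $A\rtimes\Pi$-module
$S_i$ there is a dg module $N_i$ over $(\CE\rtimes\Pi)\ten\FE$ with
cohomology $S_i\ten K[\eps]$. The $S_i$ correspond to the indecomposable
summands $Y_i$ of $\Ind Y$. Derived homomorphisms into $N_i$ over
$\CE\rtimes\Pi$ define an exact functor from the thick subcategory
generated by $\Ind Y$ to dg $\FE$-modules. It sends $Y_i$ to $\FE$ and
$Y_j$ to zero for $j\neq i$. It therefore takes values in the perfect
$\FE$-modules, which form the stable category of $\Lambda$. There the
dimension modulo $p$ is additive on triangles.

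The thick subcategory contains $R'\rtimes\Pi$, so we obtain
homomorphisms $K_0(R'\rtimes\Pi)\to\Fp$. As $\End^1(Y_j)=0$, each $Y_j$
comes from a bounded complex, by the previous proof. Thus these
homomorphisms are dual to the classes $[Y_j]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $(\xi,e)\sim(\xi',e')$. Lemma \ref{independent} with $\Pi=1$ gives
$\ell(R)\leq\ell(R')$, and equality holds by symmetry. The classes of
the summands of $Y$ are then the rows of a square integer matrix $U$
with determinant prime to $p$. Computing Euler forms, we see that the
Cartan matrices satisfy $C_R=UC_{R'}U^{\mathrm{t}}$. They thus have the
same elementary divisors, and $e$ and $e'$ have the same defect.

A subpair $(E,e)$, with $E\neq1$ elementary abelian, is tight if and
only if every strictly larger elementary abelian subpair has smaller
defect. Let $(E,e)$ be tight, let $\xi\in E_K$ be generic over $k$, and
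let $(\xi,e)\sim(\xi',e')$. By Proposition \ref{linear}, corresponding
vectors have the same transcendence degree. So $|E|\leq|E'|$.

Let $(E_1',e_1')\geq(E',e')$ be elementary abelian of the same defect,
let $\eta'$ be a generic vector for $E_1'$, and let
$(\eta,e_1)\sim(\eta',e_1')$, with underlying group $E_1$. Then
$|E_1'|\leq|E_1|$. Since $\eta'$ specialises to $\xi'$, Lemma
\ref{specialise} shows that $(E_1,e_1)$ contains a conjugate of
$(E,e)$. The defects are equal, so $|E_1|=|E|$. Hence $E_1'=E'$ and
$|E'|=|E|$. Thus $(E',e')$ is tight and $\xi'$ is generic. By symmetry
we obtain a bijection.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm3}} \label{geometry}

Call $(E,e)$ and $(E',e')$ {\it matched} if $(\xi,e)\sim(\xi',e')$ with
both vectors generic over $k$. For the sake of induction we do not
require tightness. Let $W$, $W'$ be the automisers as in Theorem
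\ref{thm3}, acting on the $k$-varieties $V=E_k$ and $V'=E'_k$. Let
$Z\subseteq V\times V'$ be the closure of $(\xi,\xi')$. For dimension
reasons it is a component of the rank variety of $e'Me$, hence a cone.
Let $\tilde Z$ be its normalisation, with function field $F$. Let
$\hat W$ be the stabiliser of $Z$ in $W\times W'$, and set
$$\Gamma=\hat W\cap W,\qquad\Gamma'=\hat W\cap W',\qquad
\bar W=\hat W/(\Gamma\times\Gamma').$$
The relation $\sim$ is invariant under $k$-automorphisms of $K$, and
$\xi$, $\xi'$ determine each other up to $W$, $W'$. Hence $\hat W$
projects onto $W$ and $W'$, so that
$W/\Gamma\cong\bar W\cong W'/\Gamma'$. By Proposition \ref{linear}, the
finite morphisms $\tilde Z\to V'$ and $\tilde Z\to V$ are Galois, with
groups $\Gamma$ and $\Gamma'$, respectively.

\begin{Lemma} \label{divisor}
Let $\tilde D$ be a prime divisor of $\tilde Z$, with inertia groups
$J\leq\Gamma$ and $J'\leq\Gamma'$. Let $\pi$, $\pi'$ be equations of
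its images $D\subset V$, $D'\subset V'$. Then $\pi$ and $\pi'$ have the
same order along $\tilde D$. Either $J=J'=1$, or else $D$ and $D'$ are
rational hyperplanes and $J$, $J'$ are nontrivial groups of
transvections with these axes.
\end{Lemma}

\begin{proof}
Let $\CO$ be the strict henselisation of $\tilde Z$ at $\tilde D$. Then
$\CO^J$ and $\CO^{J'}$ are those of $V'$ at $D'$ and of $V$ at $D$. The
case $J=J'=1$ is clear. If $J\neq1$, then $J$ fixes $D$ pointwise. So
$D$ is a rational hyperplane, and we take $\pi$ to be a rational linear
form. Similarly for $J'$.

Suppose that $J\neq1$ and $J'=1$. Then $\Omega_{\CO/\CO^J}$ is the
cokernel of the Jacobian matrix $\partial\xi'/\partial\xi=L'$. Its
entries are $p$-th powers in $\CO$, so its elementary divisors are
powers of $\pi^p$. On the other hand $J$ fixes $\pi^{p-1}$, and it
fixes $\eta^p-\pi^{p-1}\eta$ for every rational linear form $\eta$.
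Hence $\pi^{p-1}d\eta=0$, and $\pi^{p-1}$ kills $\Omega_{\CO/\CO^J}$.
This module is therefore zero, contradicting $J\neq1$. By symmetry, we
may assume that both groups are nontrivial.

Let $m$, $m'$ be the orders of the characters by which $J$, $J'$ act on
$\pi$, $\pi'$. They divide $p-1$. Let $\CO_1$ be the ring fixed by the
kernel of the first character. It contains $\pi$, and it is totally and
tamely ramified of degree $m$ over $\CO^J$. Normalise the valuation by
$v(\pi')=1$. Complete $\pi'$ by $\eta_1,\dots,\eta_{r-1}$ to rational
coordinates on $V'$. By Proposition \ref{linear},
\begin{equation} \label{expand}
\pi=\lambda^p\pi'+\sum_j\lambda_j^p\eta_j .
\end{equation}
The coefficients are partial derivatives of $\pi$, so they lie in the
fraction field of $\CO_1$. By separability, so do $\lambda$ and the
$\lambda_j$. The residue field of $\CO_1$ is separable over $k(D')$, so
the residues of the $\eta_j$ are linearly independent over its $p$-th
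powers. Hence the valuation of the sum in (\ref{expand}) lies in
$\frac pm\mathbb{Z}\cup\{\infty\}$. That of the first term lies in
$(1+\frac pm\mathbb{Z})\cup\{\infty\}$.

Write $v(\pi)=a/a'$ in lowest terms. Then $a'$ divides $m$, and by
symmetry $a$ divides $m'$. We have just seen that $a\equiv0$ or
$a\equiv a'$ modulo $p$. As $1\leq a,a'\leq p-1$, we get $v(\pi)=1$. So
$\pi/\pi'$ is a unit. The inertia groups fix its residue, whence
$m=m'=1$.
\end{proof}

For a closed point $x$ of $\tilde Z$, write $\Gamma_x$, $\Gamma'_x$ for
the stabilisers. Their orders are the local degrees of $\tilde Z$ at
$x$ over $V'$ and over $V$. A {\it branch} at $x$ means a prime divisor
of the henselisation at $x$.

\begin{Proposition} \label{stabilisers}
The groups $\Gamma_x$ and $\Gamma_x'$ are generated by transvections,
and they have the same order.
\end{Proposition}

\begin{proof}
Since $V$ and $V'$ are smooth, purity of the branch locus
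\cite[X.3]{SGA} shows that both groups are generated by the inertia
groups of the branches at $x$. So the first assertion follows from
Lemma \ref{divisor}. We prove the second by induction on the rank of
$E$.

Let $\tilde D$ be a divisor with nontrivial inertia, and use the
notation of Lemma \ref{divisor}. By Lemma \ref{specialise}, the
hyperplanes $D$ and $D'$ come from matched subpairs. The normalisation
$D^\nu$ of $\tilde D$ is finite over the variety $\tilde Z$ attached to
these subpairs. Let $d$ be the restriction of $\pi/\pi'$ to $D^\nu$, a
nonzero rational function.

A closed point $y$ of $D^\nu$ determines a branch at its image $x$. Let
$\pi=\pi_1,\dots,\pi_n$ be equations of the hyperplanes in the
$\Gamma_x$-orbit of $D$, and $\pi'=\pi_1',\dots,\pi'_{n'}$ those of the
$\Gamma_x'$-orbit of $D'$. The branches over $D$ form one
$\Gamma_x'$-orbit, and those over $D'$ form one $\Gamma_x$-orbit. So
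both $\prod\pi_i$ and $\prod\pi_j'$ vanish precisely on the
$\Gamma_x\times\Gamma_x'$-orbit of our branch. They do so to the same
order, by Lemma \ref{divisor}. Hence their quotient is a unit at $x$,
and on $D^\nu$ we obtain
\begin{equation} \label{norms}
d\cdot\prod_{i>1}\pi_i=(\text{a unit at }y)\cdot\prod_{j>1}\pi_j'.
\end{equation}

We claim that $d$ has order zero along every prime divisor $\Theta$ of
$D^\nu$. By Lemma \ref{divisor} for $D$ and $D'$, we can normalise
$\ord_\Theta$ so that the equations of both images of $\Theta$ have
order $1$. Take $y$ general in $\Theta$. If $n>1$, the image of
$\Theta$ in $V$ is a rational subspace $V_0$ of codimension two, lying
in all $n$ hyperplanes and fixed pointwise by $\Gamma_x$. The group
induced on $V/V_0$ is generated by transvections, so it has order $p$
or is $SL_2(p)$. Thus $n,n'\in\{1,p,p+1\}$, and (\ref{norms}) gives
$\ord_\Theta(d)=n'-n$.

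Now $\pi/\pi'$ is a unit of $\CO^J$, with the same residue as
$\partial\pi/\partial\pi'=\lambda^p$. So $d$ is a $p$-th power in a
separable extension of $k(D')$. Its conjugates over $k(D')$ lie in
$\Fp^\times d$, since the stabiliser of $\tilde D$ in $\Gamma$ rescales
$\pi$. Hence $d^{p-1}$ is a $p$-th power in $k(D')$, and
$n\equiv n'\pmod p$.

Up to symmetry it remains to exclude $n=p+1$, $n'=1$. In this case the
transvections generating $\Gamma_x'$ stabilise $D'$, and their axes
contain the image of $\Theta$, a divisor of $D'$. So $\Gamma_x'$ is a
$p$-group. The number of branches over $D$ is then a power of $p$. They
all lie over $D'$, so the stabiliser of $D$ in $\Gamma_x$ permutes them
transitively. This stabiliser acts on $D/V_0$ through all of
$\Fp^\times$, and hence so does the stabiliser of the branch given by
$y$. But the latter fixes $y$ and acts trivially on $D'$. By the first
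assertion, applied to $D$ and $D'$, it acts on $D$ through a group
generated by transvections with axis $V_0$. Since $p>2$, this is a
contradiction, and the claim is proved.

Let now $x$ be arbitrary. If both stabilisers are trivial, there is
nothing to prove. Otherwise $x$ lies on some $\tilde D$ as above, and
$d$ is a unit at a point $y$ over $x$. We use the fundamental equality
$\sum e_if_i=\deg$ in the following form. Consider a normal variety,
finite and surjective over a vector space, and a product $h$ of $s$
nonzero linear forms vanishing at the image of a given point. Sum, over
the branches at this point, the order of $h$ times the degree of the
branch over its image. The result is $s$ times the local degree.

By (\ref{norms}), $\prod_{i>1}\pi_i$ and $\prod_{j>1}\pi_j'$ have the
same divisor at $y$. Each of its branches lies over rational subspaces
on both sides, which are matched or zero. By induction it has the same
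degree over both. Also by induction, $D^\nu$ has the same local degree
at $y$ over $D$ and over $D'$. Hence $n=n'$. The same reasoning for
$\prod\pi_i$ and $\prod\pi_j'$ at $x$ gives
$n|\Gamma_x'|=n'|\Gamma_x|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Apply Proposition \ref{stabilisers} to the vertex of the cone
$\tilde Z$, which is fixed by $\hat W$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm1} and Corollary \ref{cor1}}
\label{final}

A {\it twisted $W$-set} is a finite $W$-set $\Sigma$ with an
equivariant family of classes $c_s\in H^2(W_s,k^\times)$. For
$S\leq W$, let $\ell(\Sigma,S)$ be the sum over the orbits
$s\in\Sigma/S$ of the numbers $\ell(k_{c_s}S_s)$. Define
$\ell_0(\Sigma,S)$ in the same way, counting only projective simple
modules. By Clifford theory, a crossed product $A*W$ makes the set
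$\Sigma$ of simple $A$-modules a twisted $W$-set, with
$\ell(A*S)=\ell(\Sigma,S)$. Every twisted set arises in this way from a
semisimple $A$. For such an $A$ and a normal subgroup $I$ of $W$, the
projective simple $A*I$-modules form a twisted $W/I$-set
$\Proj_I\Sigma$, and
\begin{equation} \label{stages}
\ell_0(\Sigma,S)=\ell_0(\Proj_I\Sigma,S/I)\qquad(I\leq S\leq W).
\end{equation}
Twisted sets can be restricted, induced and inflated.

\begin{Lemma} \label{transvections}
Let $T$ be a linear group over $\Fp$ generated by transvections.

\smallskip\noindent (i)
$H^1(T,k^\times)=H^2(T,k^\times)=0$, and $|T|$ determines $|O_p(T)|$.

\smallskip\noindent (ii)
Let $T\leq I$ be normal subgroups of a finite group $L$, and let
$\Sigma$ be a twisted $L/T$-set. Then $\Proj_I\Sigma$ is empty if
$O_p(T)\neq1$, and is isomorphic to $\Proj_{I/T}\Sigma$ otherwise.
\end{Lemma}

\begin{proof}
A transvection acts nontrivially on at most one composition factor of
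the natural module. So $T/O_p(T)$ is a direct product of irreducible
groups generated by transvections. As $p$ is odd, these are groups
$SL_n(p)$ or $Sp_{2n}(p)$, by McLaughlin \cite{McL}. Their Schur
multipliers are $p$-groups \cite{St}, and $T$ is generated by
$p$-elements. This gives the vanishing in (i). We have
$|T/O_p(T)|=\prod_ip^{d_i-1}(p^{d_i}-1)$ with all $d_i\geq2$. By
Zsigmondy's theorem the $p'$-part of this number determines the
$d_i\geq3$, in decreasing order, and then the number of $d_i$ equal to
$2$. This proves (i).

If $O_p(T)\neq1$, then $T$ has no projective simple module. Otherwise
it has exactly one, the Steinberg module. Its dimension is a power of
$p$ and its determinant is trivial. So the obstruction in
$H^2(L/T,k^\times)$ to extending it to $L$ has $p$-power order, and
vanishes. Tensoring with an extension gives (ii).
\end{proof}

Consider matched subpairs, with the notation of Section
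\ref{geometry}. Take $K$ to be an algebraic closure of $F$, and let
$\FG$ be its automorphism group over $k(V)^W=k(V')^{W'}$. This
profinite group maps onto $\hat W$. Say that a twisted $W$-set and a
twisted $W'$-set {\it agree over $\FG$} if there is a $\FG$-equivariant
bijection which matches the images of the classes in the groups
$H^2(\FG_s,K^\times)$.

\begin{Lemma} \label{descent}
Twisted sets which agree over $\FG$ are inflated from the same twisted
$\bar W$-set.
\end{Lemma}

\begin{proof}
The action of $\FG$ factors through $W$ and $W'$, hence through
$\bar W$. By Lemma \ref{transvections} (i), the classes on both sides
are inflated from the groups $\bar W_s$. It remains to see that
$H^2(W_s,k^\times)\to H^2(\FG_s,K^\times)$ is injective. Unique
factorisation shows that $k(V)^\times/k^\times$ is a permutation
module, so its $H^1$ vanishes. Thus $H^2(W_s,k^\times)$ embeds in
$H^2(W_s,k(V)^\times)$, and hence in the Brauer group of $k(V)^{W_s}$.
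Passage to the perfect closure is injective on classes of order prime
to $p$.
\end{proof}

Write $\Sigma_E$ for the twisted $W$-set of simple $kC_G(E)e$-modules
defined by the crossed product $kN_G(E,e)e$, and similarly
$\Sigma_{E'}$.

\begin{Proposition} \label{compare}
The twisted set $\Sigma_E$ is inflated from a twisted $\bar W$-set
$\Sigma$ such that $\ell(\Sigma,S)=\ell(\Sigma_{E'},S)$ for all
$S\leq W'$.
\end{Proposition}

\begin{proof}
For $\gamma\in\FG$ choose $n\in N_G(E,e)$ and $n'\in N_H(E',e')$ such
that $n\gamma$ fixes $\xi$ and $n'\gamma$ fixes $\xi'$. This defines
semilinear actions of $\FG$ on $KE$, $KE'$ and $Z(R)$. By Galois
descent we may choose $\alpha$ and $\alpha'$ invariant. The element $z$
of Proposition \ref{untwist} is then invariant, by uniqueness. So the
map $m\mapsto n'\gamma(m)n^{-1}$ of $e'Me$ commutes with
$m\mapsto m(\alpha+z)-\alpha'm$. It induces an isomorphism between
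$X=\Psi R_z$ and its conjugate under $n'\gamma$, and it acts on
$\End^0(X)^\op=R$ as $n\gamma$.

The morphisms between $X$ and its conjugates therefore form a crossed
product of $R$ with $\FG$. By the above, it is obtained from
$kN_G(E,e)e$ by inflation and semilinear extension of scalars. On the
other hand $X\cong Y\ten\kappa$ with $Y$ defined over $k$. By
uniqueness, $N_H(E',e')$ fixes the homotopy type of $Y$, over $K$ and
hence over $k$. So the same crossed product is obtained from
$\End(\Ind_{C'}^{N_H(E',e')}Y)^\op$, formed over $k$. The twisted
$W'$-set $\Sigma$ of simple $\End(Y)^\op$-modules thus agrees with
$\Sigma_E$ over $\FG$, and Lemma \ref{descent} applies.

For $S\leq W'$, with preimage $N_S$ in $H$, consider the map
\begin{align*}
\delta_S:\mathbb{Q}\ten G_0(kN_Se')&\longrightarrow
\mathbb{Q}\ten G_0(\End(Y)^\op*S),\\
[N]&\longmapsto[\Hom^0(Y,N)]-[\Hom^1(Y,N)].
\end{align*}
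We must show that it is bijective. Its coordinates are the Euler
pairings with the indecomposable summands of $\Ind_{C'}^{N_S}Y$. The
map $\delta_1$ is bijective by the proof of Theorem \ref{thm2}. It is
equivariant, so $\Sigma$ and $\Sigma_{E'}$ have the same permutation
character.

Let $S$ be a cyclic $p'$-group, and choose a cyclic $p'$-subgroup $\Pi$
of $N_S$ mapping onto $S$. Then $kN_Se'$ is a direct factor of
$kC'e'\rtimes\Pi$, so $\delta_S$ is surjective by Lemma
\ref{independent}. Its source and target have equal dimension, because
for such $S$
$$\ell(\Sigma,S)=\frac1{|S|}\sum_{g,h\in S}
|\Sigma^{\langle g,h\rangle}|$$
depends only on the permutation character. So $\delta_S$ is bijective.
The maps $\delta_S$ commute with induction, restriction and tensoring
with $kS$-modules. Artin's induction theorem for Brauer characters now
gives the general case.
\end{proof}

For a tight subpair $(E,e)$, let $\Delta(E)$ be the poset of tight
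subpairs properly contained in it. For a twisted $W$-set $\Sigma$ put
$$a(E,\Sigma)=\sum_\tau(-1)^{|\tau|}\ell(\Sigma,W_\tau),\qquad
a_0(E,\Sigma)=\sum_\tau(-1)^{|\tau|}\ell_0(\Sigma,W_\tau).$$
Here $\tau$ runs over the $W$-orbits of chains in $\Delta(E)$,
including the empty chain, and $|\tau|$ is the number of terms.

\begin{Proposition} \label{sums}
For corresponding tight subpairs and any twisted $\bar W$-set $\Sigma$,
we have $a_0(E,\Sigma)=a_0(E',\Sigma)$.
\end{Proposition}

\begin{proof}
We use induction on the rank. For $E_0\in\Delta(E)$, let $W_0$ be its
automiser, $L$ its stabiliser in $W$, and $I$ its pointwise stabiliser.
Then $L/I\leq W_0$. Sorting chains by their largest term and using
(\ref{stages}), we get
\begin{equation} \label{recursion}
a_0(E,\Sigma)=\ell_0(\Sigma,W)-\sum_{E_0\in\Delta(E)/W}
a_0\bigl(E_0,\Ind_{L/I}^{W_0}\Proj_I\Sigma\bigr),
\end{equation}
and similarly for $E'$. By Theorem \ref{thm3} and Lemma
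\ref{transvections}, we have $\ell_0(\Sigma,W)=\ell_0(\Sigma,W')$.

Let $x$ be a geometric point of $\tilde Z$ over a generic vector for
$E_0$. By Lemma \ref{specialise} and the proof of Theorem \ref{thm2},
its image in $V'$ is generic for a subpair $E_0'\in\Delta(E')$ matched
with $E_0$. This gives a bijection $\Delta(E)/W\to\Delta(E')/W'$. Let
$\hat I$ be the stabiliser of $x$ in $\hat W$, and $\hat L$ that of its
closure. The groups $\Gamma'$ and $\Gamma$ are transitive on the fibres
of $\tilde Z$ over $V$ and $V'$. So $\hat L$ maps onto $L$ and $L'$,
and $\hat I$ maps onto $I$ and $I'$, with kernels $\Gamma_x'$ and
$\Gamma_x$.

The groups $\Gamma_x$ and $\Gamma_x'$ are normal in $\hat L$. They are
also the stabilisers of a general closed point of the closure of $x$,
so Proposition \ref{stabilisers} applies to them. By Lemma
\ref{transvections}, either $\Proj_I\Sigma$ and $\Proj_{I'}\Sigma$ are
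both empty, or both inflate to the twisted $\hat L/\hat I$-set
$\Proj_{\hat I/(\Gamma_x\times\Gamma_x')}\Sigma$.

Let $\FG_0$ be the Galois group attached to $E_0$ and $E_0'$. The
$\hat W$-orbit of $x$ is determined by the $W$-orbit of its image in
$V$, and also by the $W'$-orbit of its image in $V'$. Hence its
stabiliser in $\FG_0$ is the preimage of $L/I\leq W_0$, and also the
preimage of $L'/I'\leq W_0'$. It maps to both groups through
$\hat L/\hat I$. Therefore the induced twisted sets occurring in
(\ref{recursion}) for $E_0$ and $E_0'$ agree over $\FG_0$. By Lemma
\ref{descent} and induction, their contributions are equal.
\end{proof}

The weight conjecture enters only through the next lemma.

\begin{Lemma} \label{weights}
We have $a(E,\Sigma)=a_0(E,\Sigma)$ for every tight subpair and every
twisted $W$-set $\Sigma$. Moreover $\ell(B)=\sum a(E,\Sigma_E)$, where
the sum runs over the conjugacy classes of tight subpairs.
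\end{Lemma}

\begin{proof}
If $(Q,f)$ is a self-centralising $B$-subpair, then $E=\Omega_1(Z(Q))$
is tight. Indeed, $Q$ lies in a defect group $P$ of the corresponding
block of $C_G(E)$, and $E\leq Z(P)\leq Z(Q)$. Next, let $(E,e)$ be
tight and let $Q$ be a $p$-subgroup of $W$. Then $C_E(Q)$ is tight. To
see this, regard $e$ as a block of the preimage of $Q$ in $G$. A
maximal subpair $(P,f)$ of this block is self-centralising in $G$, the
group $P$ maps onto $Q$, and $C_P(E)$ is a defect group of $kC_G(E)e$.
So $\Omega_1(Z(P))=C_E(Q)$.

Recall that for an equivariantly contractible poset, the alternating
sum over the orbits of chains, including the empty one, of any
conjugation invariant function of the stabilisers is zero \cite{TW}.

Twisted group algebras are sums of blocks of central $p'$-extensions.
So (AWC) gives
$$\ell(k_cS)=\sum_Q\ell_0(k_c(N_S(Q)/Q)),$$
where $Q$ runs over the classes of $p$-subgroups of $S$ and $\ell_0$
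counts projective simple modules. Insert this into $a(E,\Sigma)$. The
terms with $Q=1$ give $a_0(E,\Sigma)$. For fixed $s\in\Sigma$ and
$1\neq Q\leq W_s$, we obtain an alternating sum over the chains in
$\Delta(E)^Q$. It vanishes, because of the $N_W(Q)$-equivariant
contraction $E_0\geq C_{E_0}(Q)\leq C_E(Q)$.

The sum in the second assertion is
$\sum(-1)^{|\tau|-1}\ell(kG_\tau e)$, taken over the classes of
nonempty chains $\tau$ of tight subpairs, where $(E,e)$ is the largest
term. Apply (AWC) to each block $kG_\tau e$. Its weights belong to
self-centralising $B$-subpairs $(Q,f)\geq(E,e)$ with $Q\leq G_\tau$.
For fixed $(Q,f)$, we obtain the alternating sum of the numbers of
projective simple modules of $N_G(Q,f)_\tau/Q$ belonging to $f$. Here
$\tau$ runs over the orbits of nonempty chains of tight subpairs normal
in $(Q,f)$. This poset has the $N_G(Q,f)$-equivariant contraction
$E\geq C_E(Q)\leq\Omega_1(Z(Q))$. So the contribution of $(Q,f)$ is the
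number of weights of $B$ belonging to it. By (AWC) the total is
$\ell(B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $(E,e)$ and $(E',e')$ be corresponding tight subpairs, and let
$\Sigma$ be as in Proposition \ref{compare}. That proposition, together
with Proposition \ref{sums} and Lemma \ref{weights}, gives
$$a(E,\Sigma_E)=a_0(E,\Sigma)=a_0(E',\Sigma)=a(E',\Sigma)
=a(E',\Sigma_{E'}).$$
Summing over the bijection of Theorem \ref{thm2} and using Lemma
\ref{weights} once more, we obtain $\ell(B)=\ell(B')$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The number of ordinary irreducible characters of $B$ is $\dim Z(B)$.
For symmetric algebras $A$, the difference $\dim Z(A)-\ell(A)$ is
invariant under stable equivalences of Morita type \cite{LZZ}. So the
result follows from Theorem \ref{thm1}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
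\section{A remark on the prime $2$}

The assumption on $p$ is used in several independent ways. For $p=2$
the class $\eps$ is invertible, which affects Propositions \ref{linear}
and \ref{complex}. The weight $2$ is no longer excluded in Proposition
\ref{untwist}. The group $\Fp^\times$ in the proof of Proposition
\ref{stabilisers} is trivial. Finally, there are further irreducible
groups generated by transvections, such as symmetric groups, for which
Lemma \ref{transvections} fails. The case $p=2$ of Theorem \ref{thm1}
therefore needs a different argument.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
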